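\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{sectional}{Theorem}[section]
\newtheorem{prop}[sectional]{Proposition}
\newtheorem{lemma}[sectional]{Lemma}
\newtheorem{cor}[sectional]{Corollary}
\newtheorem{defn}[sectional]{Definition}
\newtheorem{notation}[sectional]{Notation}
\newtheorem{convention}[sectional]{Convention}
\newtheorem{construction}[sectional]{Construction}
\newtheorem{remark}[sectional]{Remark}
\numberwithin{equation}{section}

\newcommand{\Lag}{\mathsf{Lag}}
\newcommand{\Sh}{\mathsf{Sh}}
\newcommand{\Mod}{\mathsf{Mod}}
\newcommand{\Perf}{\mathsf{Perf}}
\newcommand{\Fun}{\mathsf{Fun}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\st}{star}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}
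\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\ff}{\mathfrak f}
\newcommand{\del}{\partial}
\newcommand{\dd}{\diamond}

\title{Generators and relations for Lagrangian cobordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tanaka proved that cocores and linking disks generate the Lagrangian cobordism $\infty$-category of a stopped Weinstein manifold. We prove a relative version for every Liouville manifold: deleting a mostly Lagrangian piece of the support is the Verdier quotient by the disks transverse to that piece.

For a cotangent bundle with a subanalytic isotropic stop, we then find all relations among the generators. The Ind-completed cobordism category is a category of sheaves of modules over the Lagrangian cobordism ring spectrum $\cL$. It follows that a cotangent fiber has endomorphism ring $\Sigma^\infty_+\Omega X\otimes\cL$, and that extending scalars from $\cL$ to $\ZZ$ gives the partially wrapped Fukaya category, up to idempotent completion. This proves the Nadler--Tanaka conjecture for stopped cotangent bundles.
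\end{abstract}

\maketitle

\section{Introduction}

Fix a Liouville manifold $M$ and a closed subset $\Lambda\subset M$ invariant under the Liouville flow. We call $\Lambda$ a \emph{support}. The usual example is the union of the core with the cone on a stop. Nadler and Tanaka~\cite{NT} attach to this pair a stable $\infty$-category $\Lag_\Lambda(M)$ of branes and Lagrangian cobordisms. For $M$ Weinstein, Tanaka~\cite[Theorem 3]{T} proved that it is generated by cocores and linking disks.

That theorem leaves the morphisms between the generators undetermined, and they are the subject of this paper. Each smooth Lagrangian point $z$ of a support has a transverse disk $D_z$ (Section~\ref{sec:lag}). Cocores and linking disks are examples. Our first result says that these disks generate relatively, and that they account for the whole effect of changing the support.

\begin{theorem}\label{thm:relative}
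Let $M$ be any Liouville manifold, and let $\Lambda\subset\Lambda'$ be supports such that $\Lambda'\setminus\Lambda$ is mostly Lagrangian. Let $\cD\subset\Lag_{\Lambda'}(M)$ be the stable subcategory generated by the disks $D_z$ at the smooth points of $\Lambda'\setminus\Lambda$.
\begin{enumerate}
\item Every object $L\subset M\times T^*\RR^N$ disjoint from $\Lambda\times\RR^N$ belongs to $\cD$.
\item The tautological functor induces an equivalence
\[
\Lag_{\Lambda'}(M)/\cD\simeq\Lag_\Lambda(M).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Tanaka's theorem is part (1) with $\Lambda=\emptyset$ and $M$ Weinstein. Part (1) needs only a close reading of his proof. The new content is part (2), the cobordism analogue of stop removal for wrapped Fukaya categories~\cite{GPSd}. The question of whether shrinking the support is a localization was raised in~\cite[\S1.1]{Tp}.
\end{remark}

For cotangent bundles we can describe the category completely.

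\begin{notation}
Let $\cL$ be the endomorphism ring spectrum of the point in $\Lag_{pt}(pt)$. For a closed conic $\Lambda\subset T^*X$ and a ring spectrum $R$, let $\Sh_{-\Lambda}(X;R)$ be the $\infty$-category of sheaves of right $R$-modules with microsupport in the antipodal image of $\Lambda$.
\end{notation}

\begin{theorem}\label{thm:sheaves}
Let $X$ be a closed real analytic manifold, let $\ff\subset S^*X$ be a closed subanalytic isotropic subset, and put $\Lambda=X\cup\RR_{>0}\ff$. There is an equivalence
\[
\Ind\Lag_\Lambda(T^*X)\simeq\Sh_{-\Lambda}(X;\cL).
\]
If $U\subset X$ is a smooth domain whose inward conormal misses $\ff$, then the conormal brane of $U$ corepresents sections over $U$.
\end{theorem}

The case where $X$ is a point is~\cite[Theorem 4]{T}.

\subsection{Applications of the results}

Nadler and Tanaka made several conjectures about cotangent bundles in~\cite[\S1.4]{NT}. The generation statements among them were settled in~\cite{T}. Theorem~\ref{thm:sheaves} gives their predicted description by constructible sheaves, in the subanalytic setting and up to idempotent completion. It also gives the predicted endomorphism ring.

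\begin{theorem}\label{thm:loops}
Let $X$ be closed and connected. In $\Lag_X(T^*X)$ there is an equivalence of ring spectra
\[
\End(T^*_xX)\simeq\Sigma^\infty_+\Omega_xX\otimes\cL,
\]
and $\Lag_X(T^*X)$ is the $\infty$-category of finite cell modules over this ring.
\end{theorem}

The central conjecture of the subject, \cite[Conjecture 1]{T}, says that the partially wrapped Fukaya category $\cW$ arises from $\Lag$ by extending scalars along the ring map $\cL\to H\ZZ$ of~\cite[\S1.1]{Te}. As in~\cite[\S1]{Tp}, we compare idempotent completions, written with a superscript $\pi$.

\begin{theorem}\label{thm:fukaya}
In the setting of Theorem~\ref{thm:sheaves}, there is a stable $\infty$-category $\cS$ with
\[
\Lag_\Lambda(T^*X)^\pi\simeq\cS\otimes\Perf(\cL),
\qquad
\Perf\,\cW(T^*X,\ff)\simeq\cS\otimes\Perf(H\ZZ).
\]
Thus extension of scalars along $\cL\to H\ZZ$ turns the first category into the second.
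\end{theorem}

\begin{remark}
This falls short of the full conjecture. We do not treat Weinstein manifolds other than cotangent bundles in Theorems~\ref{thm:sheaves}--\ref{thm:fukaya}. We do not compute $\cL$ or give it a commutative structure, so ``$\cL$-linear'' here refers to the displayed tensor decomposition. Nor do we compare our equivalence with the Floer-theoretic functor of~\cite{Tp}.
\end{remark}

\subsection{Remarks on the proofs}

\subsubsection{Computing morphisms}
The main tool is a shear. It removes the negative ends of a cobordism at the price of wrapping its target (Lemma~\ref{lem:shear}). If the target is already pressed against the support, the wrapping has no effect. Morphisms into such a brane can then be computed with whichever support is convenient (Proposition~\ref{prop:stopped}). This replaces the Floer-theoretic fact that disjoint branes are orthogonal.

One computation is not formal: a cobordism between two small branes may wander over all of $X$. In Section~\ref{sec:local} we show that this creates no new morphisms, by moving the wandering into the stabilization directions.

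\subsubsection{Earlier work}
The plan of combining a triangulation with stop removal is that of Ganatra--Pardon--Shende~\cite{GPSm}. Our shear plays the role of wrapping in~\cite{GPSd} and in Kuo's work on sheaves~\cite{Kuo}. Building a sheaf by testing against conormals, and concentrating a kernel near the diagonal, are ideas found in Nadler~\cite{N}. A functor out of a poset of functions is used in Floer theory in~\cite{GVZ}. Later work on cobordisms in Weinstein manifolds has computed cobordism groups~\cite{B} and bounded cone lengths~\cite{HHL}, but it does not concern morphism spectra.

Holomorphic curves enter this paper only through the results cited for Theorem~\ref{thm:fukaya}.

\section{Preliminaries}

\subsection{Geometric set-up and notation}

Let $(M,\theta)$ be a Liouville manifold of dimension $2n$, with $\omega=d\theta$. We write $\lambda\cdot x$ for the Liouville flow of $x$ for time $\log\lambda$, and $\del_\infty$ for ideal boundaries. Neighborhoods of supports are always eventually conical. We say $L$ \emph{misses $\Lambda$ at infinity} if $\del_\infty L\cap\del_\infty\Lambda=\emptyset$.

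A point of an invariant set is \emph{smooth} if the set is a Lagrangian submanifold near it. The set is \emph{mostly Lagrangian} if it is covered by countably many invariant isotropic submanifolds, and its non-smooth points are covered by countably many submanifolds of dimension less than $n$. Conic subanalytic isotropic subsets of $T^*X$ are examples.

\begin{notation}
Put $E=F=\RR$. We give $T^*E^N$ coordinates $(q,p)$ and the radial Liouville form, and we give $T^*F$ the form $\tau\,dt$. Set
\[
W_N=M\times T^*E^N,\qquad \Lambda_N=\Lambda\times E^N.
\]
\end{notation}

A \emph{brane} is an embedded, eventually conical Lagrangian with a compactly supported primitive and a tangential structure. Theorem~\ref{thm:relative} holds for any tangential structure allowed in~\cite{T}. In cotangent bundles we use gradings and Pin structures relative to the cotangent fibers.

Hamiltonians are eventually linear. Let $\psi^s_H$ be the flow of the vector field $V$ with $\omega(V,-)=dH$, and put $\psi_H=\psi^1_H$. With this sign, an isotopy $L_t$ with Hamiltonian $H_t$ has \emph{suspension} $\{(x,t,H_t(x)):x\in L_t\}$. The isotopy is \emph{nonnegative} if $H_t\geq0$ on $L_t$ near infinity.

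\begin{convention}\label{conv}
We keep two conventions of~\cite{T}, on which stabilization and mapping cones already depend.

First, a product of branes stands for its eventually conical deformation~\cite[\S7.2]{GPSd}. This deformation is unique up to contractible choice. It can be made outside any compact set, with ideal boundary as close as we like to the limit set of the product.

Second, a brane that lies over a compact subset of $E^m$ and is conical for $p\,dq$ is made radially conical, by following the linear path between the two Liouville forms. This respects $E^m$ and $T^*_0E^m$, which are conical for every form on the path.
\end{convention}

We need one product explicitly. Fix a smooth $k>0$ with $k=1$ near $0$ and $k(s)=s^2$ for $s\geq2$. For small $a>0$ put $\kappa(p)=k(a|p|)$. If $L$ has primitive $f$, its \emph{stabilization} $L\times T^*_0E^N$ is modeled by
\begin{equation}\label{eq:stab}
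L^{\dd N}=\bigl\{(\kappa(p)\cdot x,\ -f(x)\nabla\kappa(p),\ p):x\in L,\ p\in\RR^N\bigr\}.
\end{equation}

\subsection{The $\infty$-category of Lagrangian cobordisms}\label{sec:lag}

An object of $\Lag_\Lambda(M)$ is a brane in some $W_N$ that misses $\Lambda_N$ at infinity. It is identified with its stabilizations.

\begin{defn}
A \emph{cobordism} $K\to L$ is a brane in $W_N\times T^*F$ equal to $K\times F$ for $t\ll0$ and to $L\times F$ for $t\gg0$. A \emph{homotopy} between cobordisms $Q_0,Q_1$ is a brane in $W_N\times T^*F\times T^*\RR$, with last coordinates $(u,\upsilon)$. It is collared by $Q_0,Q_1$ in the $u$ direction and by $K,L$ in the $t$ direction.

A cobordism or homotopy is \emph{$\Lambda$-avoiding} if, for some $T$, its part in $\{\tau<-T\}$ stays outside a neighborhood of $\Lambda_N$. It is \emph{bounded below} if that part is empty.
\end{defn}

Morphisms in the homotopy category are $\Lambda$-avoiding cobordisms, up to stabilization and $\Lambda$-avoiding homotopy. In general, $k$-simplices are collared branes over a $k$-cube, which is collapsed onto the simplex. We write $\hom_\Lambda$ for morphism spectra.

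\begin{sectional}[\cite{NT}; see {\cite[\S2.3]{T}}]\label{thm:NT}
Let $\Lambda$ be a support.
\begin{enumerate}
\item $\Lag_\Lambda(M)$ is stable. Up to shift, the cone of a cobordism is obtained by bending its two collars down to $\tau=-\infty$ and regarding $T^*F$ as a new factor $T^*E$.
\item An object disjoint from $\Lambda_N$ is zero.
\item A cobordism that avoids $\Lambda$ both for $\tau\ll0$ and for $\tau\gg0$ is an equivalence. In particular, so is the suspension of an isotopy that misses $\Lambda_N$ at infinity.
\end{enumerate}
\end{sectional}

The diagrams exhibiting the cone are built in the $E$ and $F$ directions alone. Hence the tautological functors $\Lag_{\Lambda'}(M)\to\Lag_\Lambda(M)$ for $\Lambda\subset\Lambda'$ are exact, as are the functors of Section~\ref{sec:local}.

For a smooth point $z\in\Lambda$, let $D_z\subset W_1$ be the linking disk of $\del_\infty\Lambda_1$ at $(z,+\infty)$, with any brane structure. Its stabilizations are the corresponding disks for the points $(z,e)\in\Lambda_N$ \cite[Lemma 3.1]{T}.

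\begin{prop}[{\cite[\S3]{T}}]\label{prop:cells}
Suppose an object $L$ meets $\Lambda_N$ only at smooth points $(z_1,e_1),\dots,(z_k,e_k)$, and does so transversely. Then $L$ is an iterated extension of $D_{z_1},\dots,D_{z_k}$.
\end{prop}

\begin{proof}
We recall Tanaka's argument in order to locate the disks. Stabilize $L$, and turn one end of $T^*_0E$ through $+\infty$ until the curve can be moved off $E$. The result is a zero object. Near $+\infty$ the ideal boundary of $W_{N+1}$ is a contactization of $W_N$. There the moving end is the Legendrian lift of a rescaled copy of $L$, translated in the Reeb direction. So it crosses $\del_\infty\Lambda_{N+1}$ transversely, once for each point of $L\cap\Lambda_N$, and we may separate the crossing times.

By \cite[Lemma 3.2]{T} and the surgery triangle of~\cite{Ts}, each crossing changes the object by a cone with the linking disk. These constructions take place near the crossing and use nothing else about $M$ or $\Lambda$.
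\end{proof}

In particular, an object that meets the support once, transversely, is equivalent to a disk $D_z$.

\subsection{Stable $\infty$-categories and sheaves}

\begin{lemma}\label{lem:full}
An exact functor $\Phi$ that is full on homotopy categories and kills no nonzero object is fully faithful.
\end{lemma}

\begin{proof}
Suppose $\Phi\alpha=0$, and let $\beta$ be the map from the target of $\alpha$ to its cone. Then $\Phi\beta$ has a left inverse, which is $\Phi\gamma$ for some $\gamma$. The cone of $\gamma\beta$ is killed by $\Phi$, so $\gamma\beta$ is invertible. Since $\beta\alpha=0$, we get $\alpha=0$. Now apply this to all shifts.
\end{proof}

We use the following facts from~\cite{KS}. See~\cite{RS} and~\cite[\S2]{Kuo} for coefficients in spectra.

\begin{sectional}\label{thm:KS}
Let $\cF$ be a sheaf of spectra on a closed analytic manifold $X$.
\begin{enumerate}
\item If $U_t$ is an increasing isotopy of smooth domains whose outward conormals miss $SS(\cF)$, then $\cF(U_1)\to\cF(U_0)$ is an equivalence.
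\item For each closed conic subanalytic isotropic $\Lambda$, there is a subanalytic triangulation $S$ for which every sheaf microsupported in $\Lambda$ is $S$-constructible. Such sheaves form a compactly generated $\infty$-category.
\item Order a triangulation $S$ by inclusion of open stars. Taking sections over stars identifies $S$-constructible sheaves with functors on $S^{op}$. The sections over $\st(\sigma)$ equal the stalk at any point of $\sigma$.
\end{enumerate}
\end{sectional}

\section{Shearing cobordisms}

\subsection{Removing negative ends}

Fix $N>n$ and a proper eventually linear function $r:W_N\to[1,\infty)$. Let $\cH_\Lambda$ be the set of Hamiltonians $H\geq0$ on $W_N$ that vanish on a neighborhood of $\Lambda_N$. ``For large $H$'' means for all $H\in\cH_\Lambda$ above some fixed element.

For a brane $L$, let $c_H:L\to\psi_HL$ be the suspension of the flow of $H$. It is bounded below. If $L$ is an object of $\Lag_\Lambda(M)$, then $c_H$ is an equivalence there.

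\begin{lemma}\label{lem:shear}
Consider cobordisms $K\to L$ in $W_N\times T^*F$.
\begin{enumerate}
\item If $Q$ is $\Lambda$-avoiding, then for large $H$ there is a $\Lambda$-avoiding homotopy from $c_H\circ Q$ to a cobordism that is bounded below.
\item Suppose $Q_0,Q_1$ are bounded below and are joined by a $\Lambda$-avoiding homotopy. Then for large $H$, the cobordisms $c_H\circ Q_0$ and $c_H\circ Q_1$ are joined by a homotopy that is bounded below.
\item If $Q$ is bounded below, then $c_H\circ Q$ and $\psi_H(Q)\circ c_H$ are joined by a homotopy that is bounded below.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: the negative ends.} Let $P$ be the cobordism in (1) or the homotopy in (2). Put $k=1$ and $\upsilon=0$ in the first case, and $k=2$ in the second. Let $P^-$ be the closure of $\del_\infty P\cap\{\tau<0\}$. It is compact. Since $P$ is $\Lambda$-avoiding, $P^-$ contains no ray with $\upsilon=0$ and $x\in\Lambda_N$.

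We may also assume that $P^-$ contains no ray with $\upsilon=0$ and $x$ in the core of $W_N$. Indeed, the core lies in $M\times\{0\}$, so such rays lie in a submanifold of dimension $2n+k$. The Legendrian $\del_\infty P$ has codimension $n+N+k$, which is larger. The rays in question have $\tau<0$ and lie away from $\Lambda_N$ and from the collars. A small Hamiltonian perturbation supported near them removes them, through $\Lambda$-avoiding branes.

By compactness there are $H_0\in\cH_\Lambda$ and $\epsilon,C_0>0$ such that, on $P^-$,
\begin{equation}\label{eq:bound}
|\tau|\leq C_0(r+|\upsilon|),
\qquad\text{and}\qquad
\tau+H_0\geq0\ \text{ where }\ |\upsilon|\leq2\epsilon r.
\end{equation}

\emph{Step 2: the shear.} Let $\rho:F\to[0,1]$ be nondecreasing, equal to $0$ for $t\ll0$ and to $1$ for $t\gg0$. The time-one map of $\rho(t)H(x)$ is
\begin{equation}\label{eq:shear}
(x,t,\tau)\longmapsto\bigl(\psi_H^{\rho(t)}x,\ t,\ \tau+\rho'(t)H(x)\bigr).
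\end{equation}
To make this conical, choose a compactly supported $\chi\geq0$ equal to $1$ on $[-C,C]$. Let $S_\rho$ be the time-one map of the eventually linear Hamiltonian
\[
\rho(t)\,H(x)\,\chi(\tau/r(x)).
\]
Along its flow $\tau$ does not decrease, and points over a neighborhood of $\Lambda_N$ are fixed. So $S_\rho$ preserves both the $\Lambda$-avoiding condition and boundedness below.

The flow of $H$ changes $r$ by a bounded factor in unit time. Hence, for $C$ large, $S_\rho$ is given by~\eqref{eq:shear} on any prescribed region $|\tau|\leq C_1r$. By~\eqref{eq:bound} we can arrange this on the collars and wherever $\tau<0$.

\emph{Step 3: parts (1) and (3).} Let $I\subset F$ be a compact interval outside which $P$ is trivial. Choose $\rho_0$ with $\rho_0'$ supported to the right of $I$, and $\rho_1$ with $\rho_1'\geq\delta>0$ on $I$. Then $S_{\rho_0}Q=c_H\circ Q$. If $H\geq H_0/\delta$, then $S_{\rho_1}Q$ is bounded below: points with $\tau\geq0$ keep that property, and the negative ends are lifted by~\eqref{eq:bound} and~\eqref{eq:shear}.

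The linear path from $\rho_0$ to $\rho_1$ gives an isotopy of cobordisms with fixed collars. Its suspension is a $\Lambda$-avoiding homotopy, and it is bounded below if $Q$ is. This proves (1). For (3), take $\rho_1'$ supported to the left of $I$ instead.

\emph{Step 4: part (2).} Let $H\geq H_0/\delta$. Choose a cutoff $\beta(|\upsilon|/r)$ equal to $1$ for $|\upsilon|\leq\epsilon r$ and to $0$ for $|\upsilon|\geq2\epsilon r$, and put
\[
h(x,\upsilon)=\beta H+(1-\beta)C_2|\upsilon|.
\]
This is eventually linear. By~\eqref{eq:bound}, we have $\tau+\delta h\geq0$ on $P^-$ for $C_2$ large.

Apply Step 2 with $h$ in place of $H$ and $\sqrt{r^2+\upsilon^2}$ in place of $r$. The flow preserves $\upsilon$, and along $\upsilon=0$ it is the previous flow. So it carries $P$ to a homotopy from $S_{\rho_1}Q_0$ to $S_{\rho_1}Q_1$ that is bounded below. Step 3 joins these to $c_H\circ Q_0$ and $c_H\circ Q_1$ by homotopies that are bounded below.
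\end{proof}

\subsection{Stopped branes}

\begin{defn}\label{def:stops}
A support $\Lambda$ \emph{stops} a brane $L\subset M$ if there are a nonnegative isotopy $(L_s)_{s\geq0}$ of $L$, missing $\Lambda$ at infinity, and a continuous function $\lambda(s)>0$ with the following property. Each neighborhood of $\Lambda$ contains $\lambda\cdot L_s$ for all large $s$ and all $\lambda\leq\lambda(s)$. We say $\Lambda$ \emph{stops $L$ backwards} if this holds for a nonpositive isotopy.
\end{defn}

When $\Lambda$ contains the core, the condition says only that $\del_\infty L_s$ eventually lies in every neighborhood of $\del_\infty\Lambda$.

\begin{lemma}\label{lem:product}
Suppose $\Lambda$ stops $L$. There is a nonnegative isotopy $\widetilde L_s\subset W_N$ of $L^{\dd N}$ such that $\del_\infty\widetilde L_s$ eventually lies in every neighborhood of $\del_\infty\Lambda_N$. Moreover, $\widetilde L_s$ is isotopic to $L_s^{\dd N}$ through branes that meet $M\times E^N$ exactly in $L_s\times\{0\}$.
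\end{lemma}

\begin{proof}
Form $L_s^{\dd N}$ by~\eqref{eq:stab} with a parameter $a(s)$. Then rotate $T^*E^N$ by the flow of $\frac12(|q|^2+|p|^2)$ through an angle $\vartheta(s)$, where $\dot\vartheta>0$ and $\vartheta$ increases from $0$ to $\pi/2$. Call the result $\widetilde L_s$.

Let $f_s$ and $h_s$ be the primitive and Hamiltonian of $L_s$. Then $|f_s|$ is bounded and $h_s$ is bounded below, locally uniformly in $s$. The Hamiltonian of $\widetilde L_s$ is
\[
\tfrac12\dot\vartheta\,(|q|^2+|p|^2)+\kappa h_s+\dot a\,f_s\,\del_a\kappa.
\]
We have $\kappa=1+O(a^2|p|^2)$ and $\del_a\kappa=O(a|p|^2)$. So this Hamiltonian is bounded below once $a(s)$ and $|\dot a(s)|$ are small enough.

Before the rotation, $|q|=O(a^2|p|)$ on the brane. For $a(s)$ small, every rotation by an angle in $[0,\vartheta(s)]$ therefore meets $M\times E^N$ only in $L_s\times\{0\}$. Finally, the rays of $L_s^{\dd N}$ with $p\neq0$ are represented by the points $(a^2\cdot x,\ O(a^2),\ p)$ with $x\in L_s$ and $|p|=1$. Taking $a(s)^2\leq\lambda(s)$, and $a(s)$ decaying fast enough, gives the convergence.
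\end{proof}

\begin{prop}\label{prop:stopped}
Suppose $\Lambda$ stops $L$, through the isotopy $L_s$.
\begin{enumerate}
\item Let $\alpha:K\to L$ be a morphism of $\Lag_\Lambda(M)$. For all large $s$ there is an equivalence $e:L\to L_s$ such that $e\alpha$ lifts to $\Lag_{\Lambda'}(M)$, for every $\Lambda'\supset\Lambda$ that $K$ and $L_s$ miss at infinity.
\item If every $L_s$ misses $\Lambda'\supset\Lambda$ at infinity, then for every object $K$ of $\Lag_{\Lambda'}(M)$,
\[
\hom_{\Lambda'}(K,L)\xrightarrow{\ \sim\ }\hom_\Lambda(K,L).
\]
\end{enumerate}
If $\Lambda$ stops $L$ backwards, the same holds for morphisms out of $L$.
\end{prop}

\begin{proof}
Represent $\alpha$ by $Q:K\to\widetilde L_0$ in $W_N$, with $N>n$. Let $w_s:\widetilde L_0\to\widetilde L_s$ be the suspension, which is bounded below. Choose $H$ as in Lemma~\ref{lem:shear}(1). By Lemma~\ref{lem:shear}(3),
\begin{equation}\label{eq:commute}
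c_H\circ w_s\circ Q\ \simeq\ \psi_H(w_s)\circ c_H\circ Q,
\end{equation}
and the right side is homotopic to a cobordism that is bounded below.

For $s$ large, $H$ vanishes near $\del_\infty\widetilde L_s$. Then $c_H:\widetilde L_s\to\psi_H\widetilde L_s$ has bounded $\tau$. It is therefore invertible for every support, and its inverse also has bounded $\tau$. So $w_s\circ Q$ is homotopic to a cobordism that is bounded below. Together with Lemma~\ref{lem:product}, this gives (1). It also gives surjectivity on $\pi_0$ in (2), because there $w_s$ is an equivalence for $\Lambda'$.

For injectivity, let $Q_0,Q_1$ be $\Lambda'$-avoiding and joined by a $\Lambda$-avoiding homotopy, all at one level $N>n$. The support $\Lambda'$ also stops $L$. By the previous paragraph, we may restart the isotopy at a later time and assume that both $Q_i$ are bounded below. Choose $H$ as in Lemma~\ref{lem:shear}(2). By~\eqref{eq:commute}, the cobordisms $c_H\circ w_s\circ Q_i$ are joined by a homotopy that is bounded below. For large $s$, the morphism $c_H\circ w_s$ is an equivalence for $\Lambda'$. Hence $Q_0\simeq Q_1$ in $\Lag_{\Lambda'}(M)$.

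Applying this to all shifts of $K$ proves (2). For the backward case, let $\rho$ run from $-1$ to $0$ and rotate in the opposite direction.
\end{proof}

\section{The proof of Theorem~\ref{thm:relative}}

Part (1) follows from Proposition~\ref{prop:cells}. Indeed, a small compactly supported perturbation keeps $L$ disjoint from $\Lambda_N$, moves it off the non-smooth points of $\Lambda'_N$, and makes it transverse to the rest.

For part (2) we must identify the cone of $c_H$. A \emph{crossing} of an isotopy $L_t$ is a pair $(x,t)$ with $x\in\del_\infty L_t\cap\del_\infty\Lambda'_N$.

\begin{lemma}\label{lem:cone}
Let $L_t$ be a nonnegative isotopy between objects of $\Lag_{\Lambda'}(M)$, whose Hamiltonian $H_t$ is positive at every crossing. Up to shift, the cone of its suspension is equivalent to a brane whose points of intersection with $\Lambda'_{N+1}$ correspond to the crossings. Transverse crossings give transverse intersections.
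\end{lemma}

\begin{proof}
Let $I$ be an interval containing the time support of $H_t$. By Theorem~\ref{thm:NT}(1), the cone is a shift of
\[
\{(x,\ t,\ \tau+H_t(x)):x\in L_t,\ (t,\tau)\in\gamma\},
\]
where the curve $\gamma\subset T^*F$ equals the zero section over $I$ and has two downward ends. By a compactly supported Hamiltonian isotopy, push $\gamma$ into $\{\tau<0\}$ so that it equals $\{\tau=-c\}$ over $I$. The resulting isotopy of branes misses $\Lambda'_{N+1}$ at infinity, since $H_t>0$ at the crossings.

The final brane meets $\Lambda'_N\times\{\tau=0\}$ where $x\in L_t\cap\Lambda'_N$ and $H_t(x)=c$. For $c$ large these points lie in the conical end, one on the ray of each crossing. Transversality is the same condition on both sides.
\end{proof}

Let $L\subset W_N$ be an object of $\Lag_{\Lambda'}(M)$, and let $H\in\cH_\Lambda$. Points where $H=0$ do not move under the flow. By Sard's theorem, the lengths of the remaining chords from $\del_\infty L$ to the isotropic pieces of $\del_\infty(\Lambda'_N\setminus\Lambda_N)$ form a null set. So after multiplying $H$ by a generic constant larger than $1$, we may assume that $\psi_HL$ misses $\Lambda'_N$ at infinity. No crossing lies in $\Lambda_N$. Lemma~\ref{lem:cone} and part (1) then show that the cone of $c_H$ lies in $\cD$. Thus $c_H$ is invertible in the quotient.

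The disks generating $\cD$ are disjoint from $\Lambda_1$, so there is an induced exact functor
\[
\Phi:\Lag_{\Lambda'}(M)/\cD\to\Lag_\Lambda(M).
\]
It is essentially surjective, because a generic Legendrian misses countably many given isotropic submanifolds. It is full, because Lemma~\ref{lem:shear}(1) writes any morphism as $c_H^{-1}\circ Q'$ with $Q'$ bounded below.

Suppose $\Phi L=0$. Apply Lemma~\ref{lem:shear}(1), for the support $\Lambda'$, to the zero endomorphism of $L$. We obtain $H'\in\cH_{\Lambda'}$ and a cobordism $Q:L\to\psi_{H'}L$ that is bounded below and is zero in $\Lag_{\Lambda'}(M)$. At a high enough level $N$, the cobordisms $Q$ and $c_{H'}$ are joined by a $\Lambda$-avoiding homotopy, since $\Phi L=0$. By Lemma~\ref{lem:shear}(2), $c_H\circ c_{H'}=0$ in $\Lag_{\Lambda'}(M)$ for large generic $H\in\cH_\Lambda$. This morphism is invertible in the quotient, so $L$ is zero there.

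Lemma~\ref{lem:full} now shows that $\Phi$ is an equivalence. \qed

\section{Conormal branes}

From now on $M=T^*X$, with $X$ closed and real analytic. In this section $\del_\infty\Lambda$ is always covered by countably many isotropic submanifolds. A \emph{domain} is an open set with smooth boundary. It is \emph{good} if its inward conormal misses $\Lambda$ at infinity. A generic domain is good.

\subsection{The object attached to an open set}

Fix an embedded curve $\gamma\subset T^*\RR$ lying over $[0,\infty)$. It comes down the fiber over $0$, equals the zero section over $[\frac12,\infty)$, and has a primitive vanishing on both ends. For a function $g$ with no critical value in $[0,\frac12]$, put
\[
g^*\gamma=\{(x,\sigma\,dg_x):(g(x),\sigma)\in\gamma\}.
\]
This is the \emph{conormal brane} $[U]$ of the domain $U=\{g>0\}$. It lies over $\overline U$, and its ideal boundary is the inward conormal. Its brane structure is pulled back from $\gamma$. Up to contractible choice it depends only on $U$. The brane $[X]$ is the zero section.

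\begin{construction}\label{con:open}
Consider smooth functions $g:X\to[-1,1]$ with no critical value in $(-1,1)$ and with $\{g>0\}$ good. Order them by declaring $g<g'$ if $g\neq g'$ and, at every point, $g=-1$ or $g'=1$.

Given a chain $g_0<\dots<g_k$, consider $\sum_i\lambda_ig_i(x)$ on $X\times\Delta^k$. It has no critical value in $(-1,1)$ on any open face. Indeed, at a critical point on a face of positive dimension, the values $g_i(x)$ belonging to that face all agree, so they equal $\pm1$.

Pull this function back to the cube. Explicitly, put $G_0=g_0$ and
\[
G_i=\beta(t_i)g_i+(1-\beta(t_i))G_{i-1},
\]
where $\beta$ is a smooth step function with $\beta'>0$ wherever $0<\beta<1$. Then $G_k$ is nondecreasing in each $t_i$. So $G_k^*\gamma$ is a collared brane on which each cotangent coordinate $\tau_i$ is bounded below.

These branes are compatible with faces, so they define a functor from our poset to $\Lag_\Lambda(T^*X)$. For an open set $O\subset X$, define
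\[
[O]=\colim_{\overline{\{g>-1\}}\subset O}g^*\gamma\ \in\ \Ind\Lag_\Lambda(T^*X).
\]
The colimit is filtered. The assignment $O\mapsto[O]$ is a functor that preserves filtered unions, and $[\emptyset]=0$. By cofinality it commutes with shrinking $\Lambda$.
\end{construction}

For good domains $U_0\Subset U_1$, the morphism $[U_0]\to[U_1]$ is the conormal brane of a region in $X\times F$ that grows from $U_0$ to $U_1$. Any strictly growing region will do, since we can interpolate between the times at which each point enters. For an outward isotopy of domains, we get the suspension of the corresponding isotopy of branes.

\begin{lemma}\label{lem:move}
Let $U_t=\{\phi_t>0\}$ with $\del_t\phi_t\geq0$, where $\phi_0$ and $\phi_1$ define good domains. If $d\phi_t\notin\Lambda$ along $\{\phi_t=0\}$ for all $t$, then $[U_0]\to[U_1]$ is an equivalence.
\end{lemma}

\begin{proof}
If $\del_t\phi_t>0$, the ends of the cobordism are spanned by the covectors $(d\phi_t,\del_t\phi_t)$, so Theorem~\ref{thm:NT}(3) applies. In particular, the colimit defining $[U]$ is eventually constant for a good domain $U$, and our two uses of the notation agree. For the general case, use $\phi_t-\epsilon(1-t)$ and two-out-of-three.
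\end{proof}

\begin{lemma}\label{lem:support}
Suppose $\Lambda$ lies over a closed set $A\subset X$. If $O\subset O'$ and $O\cap A=O'\cap A$, then $[O]\to[O']$ is an equivalence.
\end{lemma}

\begin{proof}
Take compact sets $C\subset O$ and $C'\subset O'$, and a good domain $U'=\{g>0\}$ with $C\cup C'\subset U'\Subset O'$. The compact set $\overline{U'}\setminus O$ is disjoint from $A\cup C$. Choose a generic $\chi\geq0$ that is large on it and vanishes near $A\cup C$.

For small $\epsilon>0$, Lemma~\ref{lem:move} applies to $\phi_t=g-(1-t)(\epsilon+\chi)$, because over $A$ this only moves $\del U'$ slightly. We get an equivalence $[U]\to[U']$ with $C\subset U\Subset O$. Such pairs $(U,U')$ are cofinal.
\end{proof}

\subsection{Stopped open sets}

Suppose $\Lambda\supset X$. We say $\Lambda$ \emph{stops} an open set $O$ if $O$ is exhausted by an outward isotopy of good domains $U_s$ whose inward conormals eventually lie in every neighborhood of $\del_\infty\Lambda$. Then $[O]\simeq[U_s]$, and $\Lambda$ stops this brane in the sense of Definition~\ref{def:stops}. The sets $\emptyset$ and $X$ are always stopped.

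\begin{lemma}\label{lem:subanalytic}
For each subanalytic open set $O$, there is a subanalytic isotropic support $\Lambda_O$ such that every subanalytic isotropic support containing $\Lambda_O$ stops $O$.
\end{lemma}

\begin{proof}
Write $O=\{g>0\}$ with $g\geq0$ subanalytic and of class $C^2$ \cite[4.22]{DM}. Let $\Lambda_O$ consist of the zero section together with all limits over $\del O$ of positive multiples of $dg|_O$. This set is closed and subanalytic. It is isotropic, because it is conormal to the strata of a Thom stratification of $g$~\cite{Loi}.

Let $\Lambda\supset\Lambda_O$ be subanalytic and isotropic. The Liouville form vanishes on $\Lambda$, so $g$ is constant along curves in the subanalytic set $\{x:dg_x\in\Lambda\}$. Hence $g$ takes finitely many values there, and $dg\notin\Lambda$ on $\{0<g<\epsilon\}$ for some $\epsilon$. Approximate $g|_O$ by a smooth function in the fine $C^1$ topology, and take its superlevel sets.
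\end{proof}

\begin{lemma}\label{lem:test}
Suppose $\Lambda\supset X$ stops $O$ and $O'$, where $O\subset O'$. Let $B$ be a good domain such that $O$ and $O'$ agree on a closed neighborhood $A$ of $\overline B$. Then
\[
\hom_\Lambda([B],[O])\xrightarrow{\ \sim\ }\hom_\Lambda([B],[O']).
\]
\end{lemma}

\begin{proof}
Let $\Lambda'$ be the union of $\Lambda$ with the inward conormal of a slight shrinking of $B$. Let $\Lambda''$ be the part of $\Lambda'$ lying over $A$. Consider
\[
\hom_\Lambda([B],[O])\longleftarrow\hom_{\Lambda'}([B],[O])\longrightarrow\hom_{\Lambda''}([B],[O]).
\]
The exhaustion of $O$ eventually misses $\Lambda'$ at infinity, so the left map is an equivalence by Proposition~\ref{prop:stopped}(2). Shrinking $B$ shows that $\Lambda''$ stops $[B]$ backwards, through branes missing $\Lambda'$ at infinity. So the right map is an equivalence too. The same holds for $O'$. Now apply Lemma~\ref{lem:support} to $\Lambda''$.
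\end{proof}

\subsection{Descent}

In this subsection $\Lambda\supset X$ is subanalytic and isotropic.

\begin{lemma}\label{lem:balls}
Let $z$ be a smooth point of $\Lambda$. Up to shift, $D_z$ is equivalent to one of the following, where the balls are good and arbitrarily small:
\begin{enumerate}
\item $[B]$, if $z$ lies in the zero section;
\item otherwise, the cone of $[B_-]\to[B_+]$, for an outward isotopy of balls whose only crossing is at $z$.
\end{enumerate}
Hence arbitrarily small good balls generate $\Lag_\Lambda(T^*X)$.
\end{lemma}

\begin{proof}
In the first case, $\Lambda$ equals the zero section over a neighborhood of $z$. Over that neighborhood $[B]$ is isotopic to $T^*_zX$, which meets $\Lambda$ once.

In the second case, take a small ball that has $z$ as an inward conormal and is otherwise generic. Pushing its boundary slightly in and out gives an isotopy with one transverse crossing. Apply Lemma~\ref{lem:cone} and Proposition~\ref{prop:cells}. The last claim is Theorem~\ref{thm:relative}(1) for the pair $\emptyset\subset\Lambda$.
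\end{proof}

\begin{prop}\label{prop:descent}
For open sets $O_1$ and $O_2$, the object $[O_1\cup O_2]$ is the pushout of $[O_1]\leftarrow[O_1\cap O_2]\to[O_2]$.
\end{prop}

\begin{proof}
Call a pair of open sets \emph{locally nested} if every point of $X$ has a neighborhood on which one of them contains the other. Given subanalytic open sets $V_i\Subset V_i'\Subset O_i$, the pair $(V_1\cup V_2)\cap V_i'$, $i=1,2$, is locally nested. Such pairs exhaust $(O_1,O_2)$. So we may assume that $(O_1,O_2)$ is subanalytic and locally nested.

It suffices to prove the claim for a larger support. By Lemma~\ref{lem:subanalytic}, we may therefore assume that $\Lambda$ stops all four sets. Let $C$ be the total cofiber of the square, and let $B$ be a small good ball. Near $\overline B$, one $O_i$ contains the other. By Lemma~\ref{lem:test}, the functor $\hom_\Lambda([B],-)$ then inverts two parallel sides of the square, so it kills $C$. Lemma~\ref{lem:balls} gives $C=0$.
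\end{proof}

\section{The local computation}\label{sec:local}

Put $\cE=\Lag_{pt}(pt)$. It is generated by the point, so $\Ind\cE\simeq\Mod_\cL$ \cite[Theorem 4]{T}. For any support, taking the product with the zero section is an exact functor $\varpi^*:\cE\to\Lag_\Lambda(T^*X)$. It sends the point to $[X]$.

\begin{prop}\label{prop:local}
For $x\in X$, the functor $\varpi^*:\cE\to\Lag_{T^*_xX}(T^*X)$ is an equivalence.
\end{prop}

\begin{proof}
For a pointed manifold $(Y,y)$, write $\cC(Y)=\Lag_{T^*_yY}(T^*Y)$. We use $Y=X$, $E^m$ and $X\times E^m$, with base points $x$, $0$ and $(x,0)$, and we apply Convention~\ref{conv} to the factor $E^m$.

A quarter turn of $T^*E^m$ exchanges $E^m$ with $T^*_0E^m$. It turns the product with $E^m$ into stabilization, so that product is an equivalence. If $D\subset E^m$ is a round disk about $0$, then $[D]$ is isotopic to $E^m$ through branes missing $T^*_0E^m$ at infinity. Thus we have equivalences
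\begin{equation}\label{eq:disk}
-\times[D]:\ \cE\xrightarrow{\ \sim\ }\cC(E^m),
\qquad
-\times[D]:\ \cC(X)\xrightarrow{\ \sim\ }\cC(X\times E^m).
\end{equation}

\emph{Step 1: pulling back.} Let $\Omega\subset Y$ be a compact submanifold of codimension zero with $y$ in its interior. Let $\pi:\Omega\to X$ be a fiber bundle with $\pi(y)=x$. Choose a collar $\del\Omega\times[0,1)$ along whose lines $\pi$ is constant.

For a brane $L$, the pullback $\pi^*L$ consists of the pulled-back covectors, with the other coordinates unchanged. It is embedded and eventually conical, and it inherits a brane structure. In the collar it is a product with the zero section of $T^*[0,1)$. Replace this factor by $\gamma$, and call the result $L_\Omega$.

The same construction applies to cobordisms of every dimension. Near $y$ it is just $\pi^*$, so it preserves the avoiding condition. We obtain an exact functor $\cC(X)\to\cC(Y)$ with two properties.
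\begin{enumerate}
\item[(a)] An isotopy of $(\Omega,\pi)$ through such data does not change the equivalence class of $L_\Omega$.
\item[(b)] If $\Omega\Subset\Omega'$ is a subbundle, then $L_\Omega\simeq L_{\Omega'}$.
\end{enumerate}
Property (a) is Theorem~\ref{thm:NT}(3). For (b), take a region in $Y\times F$ growing from $\Omega$ to $\Omega'$. It is again a bundle over $X$, and applying the construction to it gives a cobordism $L_\Omega\to L_{\Omega'}$. This cobordism is trivial near $y$, so it is an equivalence.

\emph{Step 2: a retraction.} Choose an embedding $\iota:X\to E^m$ with $\iota(x)=0$, and a closed tubular neighborhood $\pi:\nu\to X$. Define $R:\cC(X)\to\cE$ by composing $L\mapsto L_\nu$ with the inverse of~\eqref{eq:disk}.

For $A\in\cE$ we have $(\varpi^*A)_\nu=A\times[\nu]$. For a small disk $D\Subset\nu$, the cobordism $[D]\to[\nu]$ is trivial near $0$. Its product with $A$ is therefore an equivalence, natural in $A$ on homotopy categories (compare~\cite[\S5.1]{T}). Hence $R\varpi^*\simeq\mathrm{id}$ on homotopy categories.

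\emph{Step 3: $\varpi^*$ is essentially surjective.} Let $L\in\cC(X)$. Regard $X\times\nu$ as a bundle over $X$ by $(x',e)\mapsto\pi(e)$. Then
\[
L_{X\times\nu}=X\times L_\nu\simeq\varpi^*(RL)\times[D].
\]
The graph of $\iota$ is a section of this bundle passing through $(x,0)$. Let $\Omega$ be a small fiberwise disk neighborhood of the graph. By (b), $L_\Omega\simeq L_{X\times\nu}$.

Now $(\Omega,\pi)$ is a tubular neighborhood of the graph in $X\times E^m$. The isotopy $(x',e)\mapsto(x',e-s\iota(x'))$ fixes $(x,0)$ and carries the graph to $X\times\{0\}$. By uniqueness of tubular neighborhoods, $(\Omega,\pi)$ is isotopic to $X\times D$ with its first projection. By (a), $L_\Omega\simeq L\times[D]$.

We have shown that $L\times[D]\simeq\varpi^*(RL)\times[D]$. By~\eqref{eq:disk}, $L\simeq\varpi^*(RL)$.

Steps 2 and 3 imply that $R$ is full, is essentially surjective, and kills no nonzero object. By Lemma~\ref{lem:full} it is an equivalence, and hence so is $\varpi^*$.
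\end{proof}

\begin{cor}\label{cor:stalk}
Let $\Lambda\supset X$, and let $B$ be a good ball. Then the composite
\[
\cL\xrightarrow{\ \varpi^*\ }\hom_\Lambda([X],[X])\longrightarrow\hom_\Lambda([B],[X])
\]
is an equivalence.
\end{cor}

\begin{proof}
Fix $x\in B$. The support $X$ stops $[X]$, through the constant isotopy. The support $T^*_xX$ stops $[B]$ backwards, by shrinking $B$ to $x$. By Proposition~\ref{prop:stopped}(2), the spectrum $\hom([B],[X])$ is the same for the four supports
\[
\Lambda\ \supset\ X\ \subset\ X\cup T^*_xX\ \supset\ T^*_xX.
\]
For the last of these, $[B]\to[X]$ is an equivalence by Lemma~\ref{lem:support}. Now apply Proposition~\ref{prop:local}.
\end{proof}

\section{The proof of Theorem~\ref{thm:sheaves}}

\subsection{The sheaf of an object}

Let $\Lambda\supset X$ be subanalytic and isotropic. For $Y\in\Ind\Lag_\Lambda(T^*X)$, put
\[
GY(O)=\hom_\Lambda([O],Y).
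\]
This is a sheaf of spectra, by Proposition~\ref{prop:descent} and compatibility with filtered unions. Its stalks are filtered colimits of the spectra $\hom_\Lambda([B],Y)$ over good balls, so $G$ preserves colimits. By Lemma~\ref{lem:balls}, $G$ is conservative.

\begin{lemma}\label{lem:ss}
We have $SS(GY)\subset-\Lambda$.
\end{lemma}

\begin{proof}
Suppose $\phi(x)=0$ and $-d\phi_x\notin\Lambda$. Choose a good domain $U$ that equals $\{\phi<0\}$ near $x$. We must show that
\[
\colim_{B\ni x}\ \fib\bigl(GY(B)\to GY(B\cap U)\bigr)=0.
\]
By descent, each term equals $\fib(GY(U\cup B)\to GY(U))$. The sets $U\cup B$ are interleaved with the domains $U'$ obtained from $U$ by a small outward bump at $x$. For these, $[U]\to[U']$ is an equivalence by Lemma~\ref{lem:move}.
\end{proof}

\begin{lemma}\label{lem:image}
Let $\Lambda\subset\Lambda'$ be subanalytic isotropic supports containing $X$. The right adjoint
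\[
\Ind\Lag_\Lambda(T^*X)\to\Ind\Lag_{\Lambda'}(T^*X)
\]
is fully faithful and commutes with $G$. Its image consists of the objects $Y$ with $SS(GY)\subset-\Lambda$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:relative}(2), the right adjoint is fully faithful, and its image is the right orthogonal of the disks $D_z$ with $z\in\Lambda'\setminus\Lambda$. It commutes with $G$ by adjunction. So Lemma~\ref{lem:ss} gives one inclusion.

Conversely, suppose $SS(GY)\subset-\Lambda$. By Lemma~\ref{lem:balls}, $\hom(D_z,Y)$ is a shift of the fiber of $GY(B_+)\to GY(B_-)$. The inward conormals of the intermediate balls meet $\Lambda'$ only along the ray of $z$, so they miss $\Lambda$. The fiber therefore vanishes, by Theorem~\ref{thm:KS}(1).
\end{proof}

\begin{lemma}\label{lem:extension}
The sheaf $G[X]$ is constant with stalk $\cL$. If $\Lambda$ stops $O$, the map $G[O]\to G[X]$ identifies $G[O]$ with the extension by zero of the constant sheaf on $O$.
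\end{lemma}

\begin{proof}
The first claim is Corollary~\ref{cor:stalk}. By Lemma~\ref{lem:test}, the map is an equivalence on stalks at points of $O$. It remains to show that the stalk of $G[O]$ vanishes at each $x\notin O$.

Let $U_s$ be the exhaustion of $O$. An element of a homotopy group of the stalk is represented by a morphism $\alpha:[B][k]\to[U_0]$, where $B\ni x$ is a good ball. Choose $s<s'$ large, and let $\Lambda'$ be the union of $\Lambda$ with the inward conormal of $U_{s'}$. Both $[B]$ and $[U_s]$ miss $\Lambda'$ at infinity. By Proposition~\ref{prop:stopped}(1), after composition with an equivalence, $\alpha$ lifts to a morphism $[B][k]\to[U_s]$ for the support $\Lambda'$.

Now $\Lambda'$ stops the open set $U_{s'}$, and $[U_s]\simeq[U_{s'}]$ for this support. Take a good ball $B'$ with $x\in B'\Subset B\setminus\overline{U_{s'}}$. Lemma~\ref{lem:test}, applied to $\emptyset\subset U_{s'}$, gives $\hom_{\Lambda'}([B'],[U_s])=0$. So $\alpha$ vanishes on $B'$.
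\end{proof}

\subsection{The module structure}

Now take $\Lambda$ as in Theorem~\ref{thm:sheaves}. Choose a triangulation $S$ for $-\Lambda$ as in Theorem~\ref{thm:KS}(2). By Lemma~\ref{lem:subanalytic}, there is a subanalytic isotropic $\Lambda'\supset\Lambda$ that stops every open star. We work in $\Lag_{\Lambda'}(T^*X)$ and put $P_\sigma=[\st(\sigma)]$.

By Lemma~\ref{lem:extension}, each sheaf $GP_\sigma$ is $S$-constructible. Theorem~\ref{thm:KS}(3) then gives
\begin{equation}\label{eq:homs}
\begin{aligned}
\hom(P_\sigma,P_{\sigma'})&\xrightarrow{\ \sim\ }\hom(P_\sigma,[X])\xleftarrow{\ \sim\ }\cL&&\text{if }\sigma\leq\sigma',\\
\hom(P_\sigma,P_{\sigma'})&=0&&\text{otherwise.}
\end{aligned}
\end{equation}

Since the point generates $\cE$, the map $P_\sigma\to[X]$ induces an equivalence $\hom(pt,A)\simeq\hom(P_\sigma,\varpi^*A)$ for every $A\in\cE$. So a left adjoint $\varpi_!$ to $\varpi^*$ is defined on the stable subcategory generated by the $P_\sigma$. It satisfies $\varpi_!P_\sigma=pt$, naturally in $\sigma$.

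Write $\langle P_\sigma\rangle$ for the stable subcategory generated by $P_\sigma$. By~\eqref{eq:homs}, $\varpi_!$ is an equivalence on morphisms from $\langle P_\sigma\rangle$ to $\langle P_{\sigma'}\rangle$ whenever $\sigma\leq\sigma'$. In particular it restricts to an equivalence $\langle P_\sigma\rangle\simeq\cE$.

Let $\mathcal K\subset S\times\Lag_{\Lambda'}(T^*X)$ be the full subcategory of pairs $(\sigma,Y)$ with $Y\in\langle P_\sigma\rangle$. We have just shown that $(\sigma,Y)\mapsto(\sigma,\varpi_!Y)$ is an equivalence $\mathcal K\simeq S\times\cE$. Inverting it gives a functor
\[
S\times\cE\to\Lag_{\Lambda'}(T^*X),
\]
exact in the second variable, whose restriction to $S\times\{pt\}$ is $\sigma\mapsto P_\sigma$. Extend it to a colimit-preserving functor
\[
\Psi:\Fun(S^{op},\Mod_\cL)\to\Ind\Lag_{\Lambda'}(T^*X).
\]
It sends the free generators to the compact objects $P_\sigma$, so it is fully faithful by~\eqref{eq:homs}. Its right adjoint $\Psi^R$ sends $Y$ to a diagram of $\cL$-modules whose underlying diagram of spectra is $\sigma\mapsto GY(\st(\sigma))$.

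We claim that the image of $\Psi$ consists of the objects $Y$ for which $GY$ is $S$-constructible. Objects in the image have this property, because $G$ preserves colimits. Conversely, suppose $GY$ is $S$-constructible. Applying $G$ to the counit $\Psi\Psi^RY\to Y$ gives a map of $S$-constructible sheaves that is an equivalence on every star. Since $G$ is conservative, the counit is an equivalence.

Thus $\Psi$ identifies $S$-constructible sheaves of $\cL$-modules with a full subcategory of $\Ind\Lag_{\Lambda'}(T^*X)$, on which $G$ is the functor forgetting the module structure. Every sheaf microsupported in $-\Lambda$ is $S$-constructible. Lemma~\ref{lem:image} therefore gives
\[
\Ind\Lag_\Lambda(T^*X)\simeq\Sh_{-\Lambda}(X;\cL).
\]
By the definition of $G$, the brane $[U]$ corepresents sections over $U$. \qed

\subsection{The proofs of Theorems~\ref{thm:loops} and~\ref{thm:fukaya}}

For Theorem~\ref{thm:loops}, give $X$ an analytic structure and take $\ff=\emptyset$. Then $\Sh_{-\Lambda}(X;\cL)$ consists of local systems of $\cL$-modules, that is, of modules over $\Sigma^\infty_+\Omega_xX\otimes\cL$. The fiber $T^*_xX$ is a shift of $[B]$ for a small ball $B\ni x$. It corepresents the stalk, so it corresponds to the free module of rank one, up to shift. It generates $\Lag_X(T^*X)$ by Theorem~\ref{thm:relative}(1). This proves Theorem~\ref{thm:loops}.

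For Theorem~\ref{thm:fukaya}, let $\cS$ be the category of compact objects of $\Sh_{-\Lambda}(X;\mathbb S)$, where $\mathbb S$ is the sphere spectrum. For any ring spectrum $R$, an object of $\Sh_{-\Lambda}(X;R)$ is an $R$-module in $\Sh_{-\Lambda}(X;\mathbb S)$. By~\cite[Theorem 4.8.4.6]{HA},
\[
\Sh_{-\Lambda}(X;R)\simeq\Sh_{-\Lambda}(X;\mathbb S)\otimes\Mod_R.
\]
Its compact objects are therefore $\cS\otimes\Perf(R)$. For $R=\cL$, they form $\Lag_\Lambda(T^*X)^\pi$, by Theorem~\ref{thm:sheaves}. For $R=H\ZZ$, we use \cite[Theorem 1.1 and Remark 1.2]{GPSm}, which identifies the compact objects of $\Sh_{-\Lambda}(X;\ZZ)$ with $\Perf\,\cW(T^*X,\ff)$ for every closed subanalytic isotropic $\ff$. This proves Theorem~\ref{thm:fukaya}. \qed

\end{document}
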